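\documentclass[onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{remark}{\bf Remark}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\ma{{\mathcal A}}
\def\mw{{\mathcal W}}
\def\mk{{\mathcal K}}
\def\md{{\mathcal D}}
\def\mt{{\mathcal T}}
\def\sk{C_{SK}}

\begin{document}
\title{Secure Channel Simulation and Secret Key Generation Are Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gohari, Yassaee and Aref gave a single-letter inner bound for secure channel simulation by two terminals. We give codes that need no secret key on instances where that bound asks for an arbitrarily large key rate. We then show that no computable formula can close the gap: no algorithm separates the instances that need no key from those that need a key of any prescribed rate. This holds even for function computation with unlimited public discussion and no side information at the eavesdropper. We also show that the secret key capacity of the two-terminal source model cannot be computed, even to within an additive constant. In particular, the upper bound of Gohari and Anantharam on this capacity is not tight.
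\end{abstract}

\section{Introduction}
In secure channel simulation, two terminals observe i.i.d.\ copies of $X_1$ and $X_2$. They use a shared key and public discussion to produce i.i.d.\ copies of $Y_1$ and $Y_2$ with a prescribed conditional law. An eavesdropper who holds copies of $Z$ must learn nothing more about a secret $S$. Without secrecy the rate region has a computable single-letter description \cite{YGA}. With secrecy, Gohari, Yassaee and Aref \cite{GYA} proved an inner bound, and we know of no better general one. Matching converses are known for some function computation problems \cite{TNG,Tyagi}, while the general case is left open in \cite{Tyagi}. One would like to improve the bound of \cite{GYA} until it becomes an exact formula like that of \cite{YGA}. We show that the bound can be beaten by an arbitrary amount, and that no such formula exists.

The same work also considers key generation in the source model of \cite{Maurer,AC}, whose capacity has been open since 1993. The best known general bounds are those of \cite{GA}. The lower bound is known not to be tight \cite{GGK}. Abin and Gohari \cite{AG} conjecture that the upper bound is not tight either, and propose a binary source as a candidate. The older intrinsic information bound can be positive when the capacity is zero \cite{PGR}. We prove that the capacity is uncomputable, and that the upper bound of \cite{GA} exceeds it by arbitrarily large amounts. Earlier results of this kind concern other settings, such as networks of unbounded size \cite{Li}, or rate-limited one-way key generation with the pmf given by computable reals \cite{BSP}. Here there are two terminals, and the input is a finite table of rational probabilities.

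The source of undecidability is the theorem on subgroup tests with which Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} refuted the Aldous--Lyons conjecture. Our main step is a converse showing that every good code for certain instances determines permutations of the $n$ letters of the block, and that secrecy forces these permutations to pass the test.

Section \ref{sec:review} gives an example and collects the tools. Section \ref{sec:sim} treats secure channel simulation, and Section \ref{sec:key} treats key generation.

\textbf{Notation}: Alphabets are finite, logarithms are binary and $\F=\mathbb{F}_2$. We write $x_Q=(x_s:s\in Q)$, and $|U|$ for the length of a bit string $U$. The \emph{surprisal} of $U$ given $C$ is the random variable $\imath(U|C)=-\log p(U|C)$.

\section{Review of Inner Product Correlations and Subgroup Tests}\label{sec:review}

\subsection{An example}\label{sec:example}
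In each letter Alice and Bob see a common fair coin and a common spare bit. On heads, Alice gets a uniform $(x,\alpha)\in\F^N\times\F$, and Bob gets an independent uniform row vector $v\in\F^N$ together with $\beta=\alpha+vx$. On tails, Alice gets $y$ and Bob gets $w$, independent and uniform in $\F^N$, and Alice must output $wy$. The secret $S$ is $(y,w)$ on tails and $2N$ fresh bits on heads.

The terminals pair each tails letter with a heads letter and apply Beaver's method \cite{Beaver}. Alice sends $e=x+y$. Bob sends $E=v+w$ and $\beta+ve$. Alice outputs
\begin{equation}\label{eq:beaver}
\alpha+(\beta+ve)+Ey=wy .
\end{equation}
The messages are independent of $(y,w)$. With high probability only $o(n)$ letters stay unpaired, and for these Bob encrypts $w$ with spare bits. So no key is needed. In this example any pairing works. Later we choose $S$ so that only very special pairings do.

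\subsection{An inequality for inner products}
We use four elementary facts.
\begin{itemize}
\item[(F1)] $\Pr[\imath(U|C)>|U|+t]\le2^{-t}$. Hence $\E(\imath(U|C)-|U|)^+\le2$ and $\E(|U|-\imath(U|C))^+\le|U|-H(U|C)+2$.
\item[(F2)] Given $C$, at most $2^a$ values of $U$ have surprisal below $a$.
\item[(F3)] Let $A_j$ be functions of $A$ and $B_j$ functions of $B$, and let each $D_j$ be either $A_j$ or $B_j$. By the chain rule, $I(A;B|C)\ge\sum_jI(A_j;B_j|C,D_{<j})$.
\item[(F4)] The transcript $F$ of an interactive protocol on inputs $A,B$ satisfies $p(f|a,b)=\phi(a,f)\psi(b,f)$ and $I(A;B|F)\le I(A;B)$ \cite{Maurer,AC}. Common randomness independent of $(A,B)$ may be included in $F$.
\end{itemize}
The next lemma is a mutual information form of the Chor--Goldreich bound \cite{CG}.

\begin{lemma}\label{lem:ip}
Let $x\in\F^N$, $v\in\F^{d\times N}$, $\alpha,\beta\in\F^d$ and $C$ have any joint law. If $a+b\ge dN+k$, then
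\[
d\Pr[\imath(x|C)\ge a,\ \imath(v|C)\ge b]\le I(x,\alpha;v,\beta|C)+H(\alpha+\beta+vx)+\log(1+2^{d-k/2}).
\]
\end{lemma}
\begin{IEEEproof}
Replacing $\beta$ by $\alpha+vx$ raises the mutual information by at most $H(\alpha+\beta+vx)$. So assume that $\alpha+\beta=vx$, and fix the value of $C$. Let $G$ be the event on the left side, $g$ its probability, and $g'$ its probability when $(x,\alpha)$ and $(v,\beta)$ are drawn independently from their marginals.

Under this product law, for nonzero $\chi\in\F^d$,
\[
\E\big[1_G(-1)^{\chi^T(\alpha+\beta+vx)}\big]=\sum_{x,z}f_1(x)f_2(z)(-1)^{zx},
\]
where $z$ runs over the values of $\chi^Tv$. Here $\|f_1\|_1,\|f_2\|_1\le1$, $\|f_1\|_\infty\le2^{-a}$ and $\|f_2\|_\infty\le2^{(d-1)N-b}$. The Hadamard matrix has norm $2^{N/2}$, so the sum is at most $2^{-k/2}$. Averaging over all $\chi$, the event $G\cap\{\alpha+\beta=vx\}$ has product probability at most $2^{-d}g'+2^{-k/2}$. Two uses of the log-sum inequality give
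\[
I(x,\alpha;v,\beta)\ge g\log\frac{g}{2^{-d}g'+2^{-k/2}}+(1-g)\log\frac{1-g}{1-g'}\ge dg-\log(1+2^{d-k/2}).
\]
\end{IEEEproof}

\subsection{Subgroup tests and tile systems}
A \emph{test} consists of a finite subset $\mk$ of the free group on a finite set $\ma_0$, and a family $\md$ of subsets of $\mk$. A point in an action of this group \emph{passes} if its stabilizer meets $\mk$ in a member of $\md$.

\begin{theorem}[\cite{BCLV,BCV}]\label{thm:bclv}
There is an algorithm that maps a Turing machine $M$ to a test with the following properties. If $M$ halts, all points pass in some action on a nonempty finite set. If $M$ does not halt, there is an $\epsilon>0$ such that at least a fraction $\epsilon$ of the points fail in every finite action.
\end{theorem}

This is the main theorem of \cite{BCV}, composed with the reduction from tailored games to subgroup tests in \cite{BCLV}. We have merged the finitely many challenges of positive probability into one.

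We need a version with labelled points. Let $\ma$ consist of $\ma_0$ and its formal inverses. Let $\mw$ be the set of nonempty words over $\ma$ of length at most $k$, for some $k\ge2$. A \emph{tile system} is a finite set of tiles $c$, each having colours $\mathrm{out}_a(c)$ and $\mathrm{in}_a(c)$ for $a\in\ma$, and a set $\mw(c)\subseteq\mw$. A \emph{configuration} consists of tiles $c_1,\dots,c_n$ and arbitrary permutations $\pi_a$ of $[1:n]$, $a\in\ma$. For $g=a_1\cdots a_j$ put $\pi_g=\pi_{a_j}\circ\cdots\circ\pi_{a_1}$. A point $i$ is \emph{defective} unless
\[
\mathrm{out}_a(c_i)=\mathrm{in}_a(c_{\pi_a(i)})\ \text{ for all }a\in\ma,\qquad \pi_g(i)=i\ \text{ for all }g\in\mw(c_i).
\]
The system is \emph{solvable} if some configuration has no defective point. It is \emph{frustrated} if the fraction of defective points is bounded away from zero over all configurations.

\begin{lemma}\label{lem:tiles}
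From $M$ one can compute a tile system that is solvable if $M$ halts and frustrated otherwise.
\end{lemma}
\begin{IEEEproof}
Take the test of Theorem \ref{thm:bclv}, and choose $k$ so that $\mk$ is represented by words in $\mw$. A tile is a map $c:\mw\cup\{\emptyset\}\to[1:|\mw|+1]$ such that $\mw(c):=\{g\in\mw:c(g)=c(\emptyset)\}$ contains every word $aa^{-1}$ and meets $\mk$ in a member of $\md$. Put $\mathrm{out}_a(c)=(c(ag))_{|g|<k}$ and $\mathrm{in}_a(c)=(c(g))_{|g|<k}$.

Suppose all points of a finite action pass. Label them greedily by $\chi(i)\in[1:|\mw|+1]$ so that $\chi(\pi_g(i))\ne\chi(i)$ whenever $g\in\mw$ moves $i$. The tiles $c_i(g)=\chi(\pi_g(i))$ leave no point defective.

Conversely, given a configuration, let the free group act through $\pi_a$, $a\in\ma_0$. Suppose that neither $i$ nor any $\pi_g(i)$, $g\in\mw$, is defective. The conditions for the words $aa^{-1}$ show that each $g\in\mw$ acts on $i$ as $\pi_g$. The colours give $c_i(g)=c_{\pi_g(i)}(\emptyset)$. Hence $g$ fixes $i$ exactly when $g\in\mw(c_i)$, and $i$ passes. So the number of failing points is at most $|\mw|+1$ times the number of defective ones.
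\end{IEEEproof}

A pmf $\mu$ on tiles is \emph{balanced} if $\mathrm{out}_a(c)$ and $\mathrm{in}_a(c)$ have the same law for every $a$. The balanced pmfs form a rational polytope. It contains the tile frequencies of every configuration without defects.

\section{Secure Channel Simulation By Two Terminals}\label{sec:sim}

\subsection{The problem and the main result}
We use the model of \cite{GYA}. Alice and Bob share a key of rate $R_0$ and exchange $r$ public messages $K=K_{[1:r]}$, with Alice speaking first. Their outputs must approach the target i.i.d.\ law in total variation, jointly with the inputs. Secrecy means $|I(S^n;Z^n,K)-nI(S;Z)|\to0$, and weak secrecy allows $o(n)$. Let $R_r^*$ be the infimum of the achievable $R_0$ when the message rates are free. Define $R_\infty^*$ in the same way with no limit on the number of rounds.

The inner bound \cite[Theorem 2]{GYA} uses auxiliary variables $F_{[1:r]}$ that form a protocol for a single letter. To the rate constraints of \cite{YGA} it adds
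\begin{equation}\label{eq:gya}
I(F_{[1:i]};SZ)+I(X_1;X_2|F_{[1:i]})<R_0+I(X_1;X_2),\qquad i\in[1:r].
\end{equation}

\begin{theorem}\label{thm:main}
Fix $\Delta>0$. Consider the instances in which $p(x_1,x_2)$ is rational, $Z$ and $Y_2$ are constant, and $Y_1$ and $S$ are functions of $(X_1,X_2)$. No algorithm that halts on all these instances accepts every instance of kind (a) and rejects every instance of kind (b):
\begin{itemize}
\item[(a)] $R_0=0$ is achievable in two rounds, with $K$ exactly independent of $S^n$;
\item[(b)] $R_\infty^*\ge\Delta$, even under weak secrecy.
\end{itemize}
In particular, for each $2\le r\le\infty$, no algorithm approximates $R_r^*$ to within a fixed additive constant.
\end{theorem}

\emph{Discussion.} The example of Section \ref{sec:example} already lies far outside \eqref{eq:gya}. On tails, given $F_{[1:r]}$, the spare bit and $Y_1$, the vectors $y$ and $w$ are independent and have a constant inner product. Their joint entropy is therefore at most $N$. The coin, the spare bit and $Y_1$ carry at most three bits, so $I(F_{[1:r]};S)\ge N/2-3$. Since $I(X_1;X_2)=5/2$, the bound requires $R_0>N/2-6$ for every $r$, whereas $R_0=0$ is achievable.

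By Theorem \ref{thm:main}, every computable inner bound fails in the same way on some instance of kind (a). Every computable outer bound also has unbounded error. A single-letter region with computable cardinality bounds, such as that of \cite{YGA}, can be evaluated to any precision, since this amounts to optimizing entropies over a compact semialgebraic set. Hence secure channel simulation has no such description. Neither does the two-terminal function computation problem of \cite{Tyagi}. The theorem concerns formulas valid for all instances. It does not exclude formulas for small alphabets or for special choices such as $S=(Y_1,Y_2)$.

\subsection{The instances}
Fix a tile system, a balanced rational pmf $\mu$ and an even integer $N$. We describe one letter of the instance $\mathcal I(N,\mu)$. Both terminals see a tile $c\sim\mu$ and a uniform spare bit $\zeta$.

A \emph{feature} of the generator $a$ is a pair $(g,j)$ such that $a$ is the $j$th symbol of $g\in\mw$. For each $a\in\ma$ the letter has a \emph{supply port} and a \emph{task port}. Each of the two has one \emph{basic slot} for every feature of $a$, and one \emph{check slot}. Note that every port has basic slots from at least two words.

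The \emph{class} of a basic slot is its feature together with a colour. The colour is $\mathrm{out}_a(c)$ in a supply port and $\mathrm{in}_a(c)$ in a task port. Give the classes distinct positive even \emph{weights}, independent of $N$, and give check slots weight $1$. We write $d_s$ for the weight of slot $s$, and $d(Q)=\sum_{s\in Q}d_s$.

The terminals hold the following data.
\begin{itemize}
\item In a supply slot $s$, Alice has $x_s\in\F^N$ and $\alpha_s\in\F^{d_s}$. Bob has $v_s\in\F^{d_s\times N}$ and $\beta_s=\alpha_s+v_sx_s$.
\item In a task slot $t$, Alice has $y_t\in\F^N$ and Bob has $w_t\in\F^{d_t\times N}$.
\item For each $g\in\mw$, Alice has $h_g\in\F^N$ and Bob has $h'_g\in\F^N$. Their inner product is the \emph{coin} $\theta_g$.
\end{itemize}
In a check slot, the vector $x_s$ or $y_t$ is the sum of the corresponding vectors in the basic slots of the port. Apart from this, $x,\alpha,v,y,w,h,h'$ are uniform and independent. Alice must output $Y_1=(w_ty_t)_t$.

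The \emph{tag} $\bar v_s$ or $\bar w_t$ of a basic slot is the first half of the first row of Bob's matrix. Let $\sigma$ be the string made of
\begin{enumerate}
\item[(i)] the vectors $y_t$ of all basic slots;
\item[(ii)] all entries of all the matrices $w_t$, except the tags;
\item[(iii)] the sums $\bar w_{(g,j)}+\bar v_{(g,j+1)}$, for $g\in\mw$ and $1\le j<|g|$;
\item[(iv)] for each $g\in\mw$, the \emph{start tag} $\bar v_{(g,1)}$ if $g\in\mw(c)$ and $\theta_g=1$, and the \emph{end tag} $\bar w_{(g,|g|)}$ otherwise.
\end{enumerate}
Parts (ii)--(iv) together have length $|w|$. The secret $S$ is $(\sigma,h,h')$, padded to a fixed length with extra uniform bits that belong to Alice's input. Thus $S$ is uniform and independent of $c$. From now on the same symbols denote the data of all $n$ letters. The sets of all supply slots and all task slots are $\Sigma$ and $\mt$.

\subsection{Achievability}
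Let $\Lambda=\Lambda(N)$ be the largest number of bits in one letter.

\begin{lemma}\label{lem:ach}
Suppose a configuration without defects has tile frequencies $\mu^*$. If $\mu$ is within total variation $1/(3\Lambda)$ of $\mu^*$, then $\mathcal I(N,\mu)$ is of kind (a).
\end{lemma}
\begin{IEEEproof}
First suppose that the tiles $c_1,\dots,c_n$ admit permutations $\pi_a$ with no defect. Match supply port $a$ of letter $i$ with task port $a$ of letter $\pi_a(i)$, slot by slot. Matched slots have equal weights. For each matched pair $(s,t)$, Alice sends $e=x_s+y_t$, and Bob sends $E=v_s+w_t$ and $\beta_s+v_se$. Alice obtains $w_ty_t$ from \eqref{eq:beaver}.

Fix $h,h'$, and omit the check slots from $x$, $y$ and $e$, since the basic slots determine them. The linear map $(x,y,v,w)\mapsto(e,E,\sigma)$ is between spaces of equal dimension. We claim that it is injective. If the image is zero, then $x=y=0$, and $v,w$ vanish outside the tags. For a word $g=a_1a_2\cdots$ and a point $i$, follow the matched slots with features $(g,1),(g,2),\dots$ along the path $i,\pi_{a_1}(i),\dots,\pi_g(i)$. Every tag lies on such a path. By $E=0$ and (iii), all tags on the path are equal. Either (iv) contains its end tag, or $g\in\mw(c_{\pi_g(i)})$ and the coin at $\pi_g(i)$ is $1$. In the second case $\pi_g$ fixes $\pi_g(i)$, so $\pi_g(i)=i$ and (iv) contains the start tag of the path. Hence all tags vanish.

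The map is thus a bijection, and $(e,E)$ is independent of $(\sigma,h,h')$. The remaining messages are masked by $\beta$, which is uniform and independent of $(x,y,v,w,h,h')$. So $K$ is independent of $S^n$.

For i.i.d.\ tiles, take as many disjoint copies of the given configuration as fit into $n$ points. Identify as many points as possible with letters that carry the same tile. With probability tending to one, at most $n/(2\Lambda)$ points and at most $n/(2\Lambda)$ letters are left over. Otherwise the terminals send nothing. They use $n/2$ spare bits to create the data of a fictitious letter at each leftover point, and run the protocol above. Bob sends the matrices $w_t$ of the leftover letters under a one-time pad made of the other spare bits. For every tile sequence, $S^n$ is uniform and independent of $K$. Hence $I(S^n;K)=0$.
\end{IEEEproof}

\subsection{Converse}
Fix the tile system, and consider a sequence of codes along which $N\to\infty$. Each has its own block length $n$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to this sequence. A statement holds for \emph{almost all} slots, ports or points if the expected number of exceptions is $o(n)$.

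\begin{lemma}\label{lem:rigid}
For each $N$ in the sequence, fix tiles $c_1,\dots,c_n$. Let $F$, $A=(x,\alpha,y,\alpha',h)$ and $B=(v,\beta,w,\beta',h')$ be random variables, where $\alpha'_t,\beta'_t\in\F^{d_t}$ and $x,y$ obey the check sums. Assume the following.
\begin{itemize}
\item[(H1)] Each class has equally many supply and task slots, up to $o(n)$.
\item[(H2)] $p(a,b,f)=\phi(a,f)\psi(b,f)\prod_{s}1\{\alpha_s+\beta_s=v_sx_s\}$, and $I(A;B|F)\le d(\Sigma)$.
\item[(H3)] $\alpha'_t+\beta'_t=w_ty_t$ for almost all $t$.
\item[(H4)] $H(\sigma,h,h'|F)\ge|(\sigma,h,h')|-o(Nn)$.
\end{itemize}
Then there are permutations $\pi_a$ for which only $o(n)$ points are defective.
\end{lemma}
\begin{IEEEproof}
We write $\approx$ for equality up to $o(Nn)$, and call $U$ \emph{nearly uniform} if $H(U)\approx|U|$. Entropies are conditioned on $F$ and on the random sets of slots under discussion, of which there are boundedly many. These sets, the coins $\theta$ and the strings $\alpha,\beta,\alpha',\beta'$ have $O(n)$ bits, and $I(A;B|F)=O(n)$. So, up to $\approx$, we may add any of them to a conditioning or remove it. We may also condition an entropy of one terminal's variables on variables of the other terminal.

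Strings $U_j$ are \emph{hidden} given $C_j$ if $\sum_j(|U_j|-H(U_j|C_j))\approx0$. By the chain rule, this holds if their concatenation is nearly uniform given $C$ and each $C_j$ is a function of $(C,U_{<j})$. By (F1), it implies that $\imath(U_j|C_j)\ge|U_j|-\eta N$ for almost all $j$. Here $\eta>0$ is a small constant, which we let tend to zero sufficiently slowly. By (H3) and concavity, $\sum_tH(\alpha'_t+\beta'_t+w_ty_t)=o(n)$. So whenever we apply Lemma \ref{lem:ip} to all slots with $k\ge\eta N$, its last two terms sum to $o(n)$.

An \emph{$A$-set} is a random set of slots that is a function of $(A,F)$ and of randomness independent of $(A,B,F)$. Adding $A$-sets to $F$ preserves (H2).

\emph{Step 1: The supply is nearly uniform.} This step is in the spirit of the monotones of \cite{WW}. For $A$-sets $P\subseteq\mt$ and $Q\subseteq\Sigma$ put
\[
C_Q=\big(F,P,Q,(x,\alpha)_{\Sigma\setminus Q},(v,\beta)_Q\big).
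\]
Given $C_Q$, each indicator in (H2) depends on one terminal only, so $A$ and $B$ are independent. Apply Lemma \ref{lem:ip} with $d=1$ to $y_t$ and a row of $w_t$. For almost all $t$, if one of these two vectors has surprisal at least $(1-\eta)N$ given $C_Q$, then the other has surprisal below $2\eta N$. With (F2) this gives
\begin{equation}\label{eq:local}
(y_t)_{t\in P}\text{ hidden given }C_Q\quad\Longrightarrow\quad H(w_P|v_Q)\approx0 .
\end{equation}

First take $Q=\emptyset$. The last row of $w_t$ in a basic slot belongs to $\sigma$, so these rows are hidden given $C_Q$. It follows in the same way that $H(y|x)\approx0$. The basic $y_t$ belong to $\sigma$, and there are as many basic $x_s$. Hence the basic $x_s$ are jointly nearly uniform.

Next take $Q=\Sigma$ and $P=\mt$. The basic $y_t$ are hidden given $C_Q$, and so are the check vectors, which are independent linear functions of them. By \eqref{eq:local}, $H(w|v)\approx0$. Parts (ii)--(iv) of $\sigma$ are a function of $(v,w,\theta)$ and have entropy $\approx|w|$. By (H1), $|w|\approx|v|$. Hence $H(v)\approx H(v,w)\approx|v|$.

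\emph{Step 2: The coins may be taken independent.} Let $B^-$ be $B$ without $h'$. By (H4), the count just made also gives $H(v,w,h')\approx|v|+|h'|$. So $h'$ is nearly uniform given $B^-$. By (H2), it is independent of $A$ given $(F,B^-)$.

Number the coins of all letters, and put $C_j=(F,B^-,h'_{<j})$. Both $h_j$ and $h'_j$ are hidden given $C_j$, and
\[
H(\theta_j|A,B^-,F,\theta_{<j})\ge H(\theta_j|A,C_j)=H(\theta_j|h_j,C_j)=I(h_j,\theta_j;h'_j|C_j).
\]
By Lemma \ref{lem:ip}, the right sides sum to at least $|\theta|-o(n)$. As in \cite{Marton}, couple each $\theta_j$ in turn maximally with a fair bit, conditionally on $(A,B^-,F,\theta_{<j})$. The new bits are uniform and independent of $(A,B^-,F)$. By Pinsker's inequality they agree with almost all coins.

Using the new bits in (iv) changes $o(Nn)$ bits of $\sigma$ on average, so $\sigma$ stays nearly uniform. From now on $\theta$ denotes the new bits, and $B$ denotes $B^-$.

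\emph{Step 3: Task vectors determine supply vectors of the same total weight.} Write $P\to Q$ if $H(x_Q|y_P)\approx0$. We claim that for every $A$-set $P\subseteq\mt$ there is an $A$-set $Q\subseteq\Sigma$ with
\begin{equation}\label{eq:transfer}
P\to Q,\qquad \E\,d(Q)\ge\E\,d(P)-o(n).
\end{equation}
Let $U=(y,\alpha')_P$. By (H2),
\begin{equation}\label{eq:budget}
d(\Sigma)\ge I(U;B|F,P)+I(A;B|F,P,U).
\end{equation}

Expand the first term by (F3) over the slots $t\in P$, with $A_t=(y_t,\alpha'_t)$ and $B_t=(w_t,\beta'_t)$. Take the check slots first, with $D_t=B_t$. Then take the basic slots, with $D_t=A_t$. Since (i) and (ii) are nearly uniform, both $y_t$ and the part of $w_t$ outside the tag are hidden under the resulting conditioning. So for almost all $t\in P$, the surprisals of $y_t$ and $w_t$ are at least $(1-\eta)N$ and $(d_t-\frac12-\eta)N$. By Lemma \ref{lem:ip}, the first term is at least $\E\,d(P)-o(n)$.

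Expand the second term by (F3) over the supply slots, with conditioning $C_s=(F,P,U,(v,\beta)_{<s})$. By Step 1, the $v_s$ are hidden given $C_s$. Let $Q=\{s:\imath(x_s|C_s)<2\eta N\}$. By Lemma \ref{lem:ip}, the second term is at least $d(\Sigma)-\E\,d(Q)-o(n)$.

Now \eqref{eq:budget} gives the inequality in \eqref{eq:transfer}. By (F2), $H(x_Q|U,B)\le2\eta N|\Sigma|$, so $P\to Q$. Finally, resample $Q$ from its conditional law given $(A,F,P)$. This makes it an $A$-set and preserves \eqref{eq:transfer}.

\emph{Step 4: Classes are preserved.} Let $\rho(Q)$ be $|Q|$ minus the number of complete ports in $Q$. By Step 1, $H(x_Q)\approx N\E\rho(Q)$ and $H(y_P)\approx N\E\rho(P)$. This has two consequences.
\begin{itemize}
\item[(R1)] If $P\to Q$, then $\E\rho(Q)\le\E\rho(P)+o(n)$.
\item[(R2)] Let $P\to Q$ and $P'\to Q'$, where always $\rho(P\cup P')=\rho(P)+\rho(P')$. Then $Q$ and $Q'$ are almost disjoint, and almost no port is partitioned by them into two nonempty parts.
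\end{itemize}
For (R2), note that $I(x_Q;x_{Q'})\le I(y_P;y_{P'})+H(x_Q|y_P)+H(x_{Q'}|y_{P'})\approx0$. So $\rho(Q)+\rho(Q')-\rho(Q\cup Q')$ has mean $o(n)$. Each port contributes a nonnegative amount to it, and at least one in either of the excluded cases.

We claim that if $P$ lies in one class, of weight $d$, then we can take $Q$ in that class, with $\E|Q|\ge\E|P|-o(n)$. Use induction from the heaviest class down. By the induction hypothesis and (H1), the task slots of each heavier class determine almost all its supply slots. By (R2), the set $Q$ of \eqref{eq:transfer} contains almost no heavier slots, and we delete them. Then
\[
d(Q)\le d\,\rho(Q)-\#\{\text{ports in which $Q$ has a slot of weight below $d$}\}.
\]
This is clear in a port that $Q$ does not fill. In a port that $Q$ fills, some basic slot has weight at most $d-2$ and the check slot has weight $1$, so it holds there too. On the other hand, \eqref{eq:transfer} and (R1) give $\E\,d(Q)\ge d\,\E|P|-o(n)\ge d\,\E\rho(Q)-o(n)$. So $Q$ contains almost no lighter slots. Deleting them proves the claim.

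\emph{Step 5: The correspondence is given by permutations.} For $A$-sets of basic slots, call $Q$ a \emph{partner} of $P$ if $P\to Q$ and $\E|Q|\ge\E|P|-o(n)$. By Step 4, applied class by class, every $P$ has a partner. By (R2), partners of the parts of a partition into boundedly many sets almost partition the basic supply slots. Hence partners are unique, and respect Boolean operations, up to $o(n)$ slots.

We now use the long code test of \cite{BGS}. Identify sets with binary vectors. Let $P$ be uniform and independent of everything so far, and write its partner as $\{s:f_s(P)=1\}$. The functions $f_s$ depend only on $(A,F)$ and on fresh randomness $\xi$. They give a partner for any uniform set independent of $(A,B,F,\xi)$. So for independent uniform $P,P'$ we have $f_s(P)+f_s(P')=f_s(P+P')$ for almost all $s$.

By \cite{BLR}, a function $\F^m\to\F$ that violates this identity with probability $\epsilon$ differs from a linear function on a fraction $O(\epsilon)$ of the inputs, uniformly in $m$. Thus there are sets $J_s$, depending on $(A,F,\xi)$, such that
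\[
\Phi(P)=\{s:|P\cap J_s|\text{ is odd}\}
\]
is a partner of a uniform $P$. It is then a partner of every $A$-set $P$, because $P=(P+P')+P'$ for a fresh uniform $P'$.

Taking all basic task slots for $P$ shows that almost all $J_s$ are nonempty. Moreover, $\Phi(P\cap P')$ almost equals $\Phi(P)\cap\Phi(P')$. If $|J_s|\ge2$, the indicators of $s$ in these two sets differ by a nonzero bilinear form in $(P,P')$. For independent uniform $P,P'$ such a form equals $1$ with probability at least $1/4$. So almost all $J_s$ are singletons $\{\pi(s)\}$. Define $\pi$ arbitrarily on the other slots. Then
\begin{equation}\label{eq:pi}
\pi^{-1}(P)\text{ is a partner of }P\text{ for every $A$-set $P$ of basic task slots.}
\end{equation}
Taking for $P$ the complement of the image of $\pi$ shows that $\pi$ is almost a bijection. Taking a class for $P$ shows that $\pi$ preserves the class of almost every slot.

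Next let $P$ be a union of complete task ports chosen by fresh fair coins, and let $P'=\mt\setminus P$. Take $Q,Q'$ from \eqref{eq:transfer}. By (R2) they are almost disjoint, so by their weights and (H1) they almost cover $\Sigma$. By (R2) again, almost every supply port lies within one of them. Also by (R2), $Q$ almost avoids $\pi^{-1}(P')$, and $Q'$ almost avoids $\pi^{-1}(P)$. So almost no port meets both $\pi^{-1}(P)$ and $\pi^{-1}(P')$. But a port that $\pi$ sends to two or more task ports meets both with probability at least $1/2$. Hence $\pi$ maps almost every port into a single port.

After changing $\pi$ on $o(n)$ slots, which preserves \eqref{eq:pi}, we therefore have permutations $\pi_a$ such that $\pi$ maps supply port $a$ of letter $i$ to task port $a$ of letter $\pi_a(i)$, feature by feature. They depend only on $(A,F,\xi)$, so they are independent of $\theta$. Since classes are almost preserved, the colours match at almost all points.

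\emph{Step 6: The required paths are closed.} Fix $g\in\mw$. Let $V$ be the set of points $i$ such that (iv) contains the start tag for $g$ at letter $i$ and the end tag for $g$ at letter $\pi_g(i)$. Let $Q$ consist of the supply slots with features $(g,1),(g,2),\dots$ along the paths that start in $V$, and let $P=\pi(Q)$. These are $A$-sets. By \eqref{eq:pi} we have $P\to Q$, and since $|P|=|Q|$, also $H(y_P|x_Q)\approx0$.

Let $Q_1$ be the set of supply check slots. Let $Q_2$ be the set of basic supply slots from words other than $g$. The sets $Q,Q_1,Q_2$ are disjoint, and each $Q_j$ meets every supply port. So $x_{\Sigma\setminus Q_j}$ is nearly uniform. It follows that $I(y_P;x_{\Sigma\setminus(Q\cup Q_j)})\approx0$, and $(y_t)_{t\in P}$ is hidden given $C_{Q\cup Q_j}$. By \eqref{eq:local} and the near uniformity of $v$,
\[
H(w_P|v_Q)\le H(w_P|v_Q,v_{Q_1})+H(w_P|v_Q,v_{Q_2})+I(v_{Q_1};v_{Q_2}|v_Q)\approx0 .
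\]
Hence $H(v_Q,w_P)\le N\E\,d(Q)+o(Nn)=N\E\,d(P)+o(Nn)$.

Now count the bits of $\sigma$ that are functions of $(v_Q,w_P)$. Part (ii) contains all of $w_P$ except $|g|$ tags per path. Parts (iii) and (iv) contain $|g|-1$ sums and two tags per path. In total these are $Nd(P)+|V|N/2$ bits. Since $\sigma$ is nearly uniform, we conclude that $\E|V|=o(n)$.

Given the permutations, a point $i$ with $g\in\mw(c_i)$ and $\pi_g(i)\ne i$ lies in $V$ with probability at least $1/4$. So there are almost no such points. The expected number of defective points is thus $o(n)$, and some realization of the permutations proves the lemma.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
We first show that for a frustrated system and all large $N$, every $\mathcal I(N,\mu)$ with balanced $\mu$ is of kind (b). Otherwise there are codes with $N\to\infty$ and $n\ge N$ that have key rate at most $\Delta$, error probability at most $1/N$, and $I(S^n;K)\le n$. Let $F$ consist of $K$, the key and the spare bits. Then $I(S^n;F|c^n)=O(n)$.

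By the inequalities of Chebyshev and Markov, we can fix a tile sequence that satisfies (H1), and given which the error probability is $o(1)$ and $I(S^n;F)=O(n)$. Let $\alpha'$ be Alice's output and $\beta'=0$. Then (H3) and (H4) hold. The inputs have mutual information $d(\Sigma)$ given the tiles and spare bits, so (F4) gives (H2). Lemma \ref{lem:rigid} now contradicts frustration.

Suppose an algorithm as in the theorem exists. Given $M$, compute the system of Lemma \ref{lem:tiles}. For $N=2,4,6,\dots$, compute a finite rational $1/(3\Lambda)$-net of the polytope of balanced pmfs. Stop if the algorithm rejects $\mathcal I(N,\mu)$ for every $\mu$ in the net. If $M$ halts, this never happens, by Lemma \ref{lem:ach}. If $M$ does not halt, it happens for large $N$. So the machines that do not halt would be recursively enumerable, which is false.
\end{IEEEproof}

\begin{remark}
With randomized outputs, $R_1^*$ is uncomputable too. Remove $y,w$ from the inputs. Ask instead for outputs $(y,\alpha')$ and $(w,\beta')$ that are independent of the inputs and uniform subject to the check sums and to $\alpha'_t+\beta'_t=w_ty_t$. For each matched pair Alice sends fresh uniform $e,E,z$, with $e$ obeying the check sums. The outputs are $y_t=x_s+e$, $w_t=v_s+E$, $\alpha'_t=\alpha_s+Ey_t+z$ and $\beta'_t=\beta_s+v_se+z$. A key of rate $1$ supplies the fictitious letters and the outputs of the leftover letters, so Lemma \ref{lem:ach} gives $R_1^*\le1$. Lemma \ref{lem:rigid} applies as stated.
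\end{remark}

\section{Secret Key Generation}\label{sec:key}
Let $\sk$ be the secret key capacity of a source $p(x_1,x_2,z)$ under unlimited interactive discussion \cite{Maurer,AC}. A real function of rational pmfs is \emph{computable from above} if some algorithm, given the pmf, lists rational numbers whose infimum is the value of the function. Every computable function has this property.

\begin{theorem}\label{thm:key}
If $\Psi$ is computable from above, then $|\Psi-\sk|$ is unbounded over finite rational sources. In particular, no algorithm approximates $\sk$ to within a fixed additive constant.
\end{theorem}

\begin{remark}
The upper bound of \cite{GA}, in the form given in \cite{AG}, is
\[
\inf_{p(j|x_1,x_2)}\ \max_{UV-X_1X_2-JZ}\ I(X_1;X_2|J)+I(U;J|V)-I(U;Z|V).
\]
The alphabets of $U$ and $V$ can be bounded, and by continuity rational channels to $J$ suffice. So this bound is computable from above, although no bound on the alphabet of $J$ is known. By Theorem \ref{thm:key} it is not tight. We do not settle the particular binary source proposed in \cite{AG}.
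\end{remark}

\begin{IEEEproof}
We add two parts to $\mathcal I(N,\mu)$. The first rewards computing $Y_1$, and the second turns leakage into a loss of key. Let $N=2L^3$. Let $\bar d$ be the mean length of $Y_1$ and $d_{\max}$ its largest length. Neither depends on $L$.

For each bit $b$ of $Y_1$ add $L$ \emph{switches}. In a switch Alice has $u\in\F^L$ and a bit $\gamma$, and Bob has $u'\in\F^L$ and $\gamma'=\gamma+\langle u,u'\rangle$. Here $u,u',\gamma$ are fresh and uniform. The \emph{protected vector} of the switch is $u$ if $b=0$ and $u'$ if $b=1$.

Let $\Pi$ consist of $S$ and the protected vectors, padded with fresh bits to a fixed length $\ell$. It is uniform given the tile. Give both terminals fresh uniform strings $\kappa=(\kappa_1,\kappa_2)\in\F^\ell\times\F^\ell$. Eve observes
\[
Z=(c,\ \lambda,\ \Pi+\kappa_\lambda),
\]
where $\lambda\in\{1,2\}$ is a fresh fair coin that the terminals do not see. Put $\Gamma=2\ell+L\bar d-\sk$. Below, all quantities are conditioned on the tiles, and $\kappa,\Pi,\lambda$ refer to the whole block.

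\emph{1) Under the hypothesis of Lemma \ref{lem:ach}, $\Gamma\le d_{\max}$.} Run the protocol of that lemma, with transcript $K_0$. It succeeds except on a set of tile sequences of vanishing probability. Alice then announces $Y_1^n$, and in each switch the unprotected vector is announced by its owner. The other terminal can now compute the owner's bit $\gamma$ or $\gamma'$. Call the announced vectors $\tilde u$ and the common bits $\tilde\gamma$.

The variables $K_0,\tilde u,\tilde\gamma,\kappa,\Pi,\lambda$ are mutually independent, and $\Pi$ is uniform. So $(\kappa,\tilde\gamma)$ is independent of $(K_0,\tilde u,Z^n)$. Given these and $Y_1^n$, its entropy is at least $n(2\ell+L\bar d-\bar d)-o(n)$. Privacy amplification over independent blocks \cite{Maurer,AC} achieves this key rate.

\emph{2) For a frustrated system, $\Gamma\to\infty$ as $L\to\infty$, uniformly in balanced $\mu$.} Suppose instead that $\Gamma$ is bounded above along a sequence with $L\to\infty$. For each $L$ take a code of length $n\ge N$ with transcript $K$ and keys $T,T'$ such that $H(T|K,Z^n)\ge n(\sk-1)$ and $H(T|T')\le n$. Put $D=I(K;\kappa,\Pi)$ and $F=(K,\kappa,\zeta^n,T)$.

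The sequence $\lambda$ is independent of $(K,T,\kappa,\Pi)$, and is as likely as its complement. Therefore
\[
H(\Pi+\kappa_\lambda|K,\lambda)\ge H(\kappa_\lambda|K,\Pi,\lambda)\ge\tfrac12H(\kappa|K,\Pi)\ge n\ell-D/2 ,
\]
and
\begin{equation}\label{eq:k1}
H(T|K,Z^n)\le H(T,\kappa,\Pi|K)-H(\Pi+\kappa_\lambda|K,\lambda)\le H(T|K,\kappa)+2n\ell-D/2 .
\end{equation}
Since $\mu$ is balanced, the inputs have mutual information $(L+1)n\bar d$ given $(\kappa,\zeta^n)$. By (F4), this also bounds $I(X_1^n,T;X_2^n,T'|K,\kappa,\zeta^n)$. The chain rule then gives
\begin{equation}\label{eq:k2}
H(T|K,\kappa)+I(X_1^n;X_2^n|F)\le(L+1)n\bar d+2n .
\end{equation}
From \eqref{eq:k1} and \eqref{eq:k2} we get $D/2+I(X_1^n;X_2^n|F)\le n(\Gamma+\bar d+3)$. Also $I(F;\Pi)\le D+n+H(T|K,\kappa)$. So we can fix a tile sequence that satisfies (H1), and given which
\begin{equation}\label{eq:k3}
I(X_1^n;X_2^n|F)=O(n),\qquad I(F;\Pi)=O(Ln).
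\end{equation}

We now recover $Y_1^n$ from $F$ and the switches. Number the $m=\Theta(Ln)$ switches, and let $b_j$ be the bit that controls switch $j$. Put
\[
C_j=(F,(u,\gamma)_{<j}),\qquad a_j=\imath(u_j|C_j)/L,\qquad a'_j=\imath(u'_j|C_j)/L .
\]
By (F3), \eqref{eq:k3} and Lemma \ref{lem:ip}, we have $\sum_j\Pr[a_j\ge a,\,a'_j\ge a']=o(m)$ for any constants with $a+a'>1$. Using arbitrarily fine finite grids of such constants, and (F1) for the tails, we get
\begin{equation}\label{eq:k4}
\sum_j\E(a_j+a'_j)\le m+o(m).
\end{equation}
The bits $b_j$ have joint entropy $O(n)$. So by \eqref{eq:k3}, the protected vectors have entropy at least $Lm-O(m)$ given $(F,b)$. In particular,
\[
L\sum_j\E a_j\ge H(u|F)-m\ge L\sum_j\E(1-b_j)-O(m).
\]
With \eqref{eq:k4} this gives $\sum_j\E(a'_j-b_j)\le o(m)$.

For fixed $\eta>0$ let $G=\{j:b_j=1,\ a'_j<1-\eta\}$. Consider the entropy of $(u'_j:b_j=1)$ given $(F,b,G,X_1^n)$. By (F2) it is at most $L\sum_j\E b_j-\eta L\E|G|$. By \eqref{eq:k3} it is at least $L\sum_j\E b_j-O(m)$. So $\E|G|=o(m)$, and hence $\sum_j\E(b_j-a'_j)^+=o(m)$. Together with the previous bound, this gives
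\[
\sum_j\E|a'_j-b_j|=o(m).
\]
For each bit of $Y_1^n$, choose the one of its $L$ switches with the smallest $\E|a'_j-b_j|$, and round $a'_j$ to $\{0,1\}$. We obtain an estimate $\alpha'$ of $Y_1^n$ with $o(n)$ expected errors. It is a function of $F^+=(F,\text{all switch data})$.

The switch data and $\kappa$ are independent of the data of $\mathcal I(N,\mu)$. For that instance they act as common randomness, and $T$ can be regarded as a last message from Alice. By (F4), (H2) holds for $F^+$. Condition (H3) holds with $\beta'=0$. The switch data have $O(L^2n)=o(Nn)$ bits, so \eqref{eq:k3} gives (H4). Lemma \ref{lem:rigid} now contradicts frustration.

\emph{3) Conclusion.} Suppose that $|\Psi-\sk|\le\Delta$ for all sources, where $\Delta$ is an integer. Given $M$, compute its tile system. Search in parallel over all $L$ for one such that the algorithm for $\Psi$ certifies
\[
\Psi<2\ell+L\bar d-d_{\max}-\Delta
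\]
at every $\mu$ in the net used in the proof of Theorem \ref{thm:main}. If $M$ halts, the search never ends, by part 1. If $M$ does not halt, it ends, by part 2. Again the machines that do not halt would be recursively enumerable, a contradiction.
\end{IEEEproof}

\end{document}
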